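# The widths of all ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ellipsoid in $\mathbb R^3$ and every $p$, we identify the $p$-width with a min-max value of an explicit function of monotone step functions. For all ellipsoids of revolution, and for the flat disc, this becomes a finite formula for every $p$. For triaxial ellipsoids it gives exact values in terms of the three principal ellipses, under a sharp pinching condition.

## 1. Introduction

### Previous results

Aiex [A] computed the widths $\omega_1,\dots,\omega_8$ of the round sphere. He also treated ellipsoids sufficiently close to round, with principal ellipses of lengths $\ell_1<\ell_2<\ell_3$. He showed that $\omega_i=\ell_i$ for $i\le3$, and that $\omega_4,\dots,\omega_8$ are five of the six sums $\ell_i+\ell_j$, without determining which five.

Chodosh and Mantoulidis [CM] proved $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$ for all $p$. Their proof also determines finitely many widths of certain nearly round metrics with $\ell_1,\ell_2,\ell_3$ in arithmetic progression. The full spectrum is now also known for:

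- Zoll deformations of the round sphere, $\mathbb{RP}^2$ and the hemisphere (Marx-Kuo [M1, M2, M3]);
- flat tori and their finite quotients (Sun [S]).

Marx-Kuo, Sarnataro and Stryker [MSS] found initial segments of the spectrum of certain elongated spheres. Donato [D] computed $\omega_1,\dots,\omega_4$ for the flat disc. To my knowledge, the full spectrum was not known for any non-round ellipsoid or for the disc.

### New results

We attach numbers $0<T_1\le T$ and a function $\nu$ on $[0,T]$ to two kinds of surfaces. The function $\nu$ is the rotation number of the geodesic flow, expressed in an action variable.

**Triaxial ellipsoids.** Let the semi-axes be $R_1>R_2>R_3$. Put $F(s)=s/\prod_i|R_i^2-s|$. For $R_3^2\le\kappa\le R_1^2$ put
$$I_+(\kappa)=2\int_{R_2^2}^{R_1^2}\sqrt{F(s)(s-\kappa)_+}\,ds,\qquad I_-(\kappa)=2\int_{R_3^2}^{R_2^2}\sqrt{F(s)(\kappa-s)_+}\,ds .$$
Set $T_1=I_+(R_2^2)$ and $T=T_1+I_-(R_2^2)$, and define
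$$\nu(I_+(\kappa))=-\frac{I_-'(\kappa)}{I_+'(\kappa)}\quad(\kappa>R_2^2),\qquad \nu(T-I_-(\kappa))=-\frac{I_+'(\kappa)}{I_-'(\kappa)}\quad(\kappa<R_2^2).$$

**Unimodal surfaces of revolution.** These are smooth spheres or discs with metric $ds^2+\rho(s)^2dy^2$, where $0\le s\le S$, $y\in\mathbb R/2\pi\mathbb Z$, and $\rho$ first increases and then decreases. For a disc the decreasing part may be absent. Put $T_1=T=2S$. Let $J:[0,T]\to[0,\max\rho]$ be the inverse of
$$u\mapsto 2\int_0^S\sqrt{(1-u^2/\rho^2)_+}\,ds,$$
and put $\nu=-2\pi J'$.

**The model.** Let $\mathbb N=\{0,1,\dots\}$. Order $\mathbb L=\{(i,j)\in\mathbb N^2: i\equiv j \bmod 2\}$ lexicographically. We write its elements as $(i,j)=(2a+e,2b+e)$ with $e\in\{0,1\}$. For $(i,j)\in\mathbb N^2$ put
$$c(i,j;t)=\begin{cases}\lceil j/2\rceil+\nu(t)\lfloor i/2\rfloor,&t\le T_1,\\ \lceil i/2\rceil+\nu(t)\lfloor j/2\rfloor,&t>T_1.\end{cases}$$
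Let $\mathbb S$ be the set of finitely supported $v\in\mathbb R^{\mathbb L}$ with $\sum|v_{ij}|=T$, viewed as an infinite simplicial sphere. Let $z_v:[0,T]\to\mathbb L$ be the nondecreasing step function that takes the value $(i,j)$ on an interval of length $|v_{ij}|$. Define
$$\mathcal L(v)=\int_0^Tc(z_v(t);t)\,dt .$$
Let $w_p(\mathcal L)$ be the $p$-th $\mathbb Z_2$-cohomological min-max value of this even function, defined in §2.

**Theorem 1.** *For every triaxial ellipsoid, every unimodal surface of revolution, and every $p\ge1$, we have $\omega_p=w_p(\mathcal L)$.*

**Theorem 2.** *Consider a unimodal surface of revolution, and let $P$ range over subsets of $\mathbb Z\times\mathbb N$.*

*(a) If $\nu$ is nondecreasing, as it is for every prolate spheroid, then*
$$\omega_p=\min_{|P|=p+1}\int_0^T\max_{(m,n)\in P}\big(|m|+n\nu(t)\big)\,dt .$$

*(b) If $\nu$ is nonincreasing, as it is for every oblate spheroid, then*
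$$\omega_p=\max_{|P|=p}\int_0^T\min_{(m,n)\notin P}\big(|m|+n\nu(t)\big)\,dt .$$

*(c) For the flat unit disc,*
$$\omega_p=\max_{|P|=p}\ 2\int_0^{\pi/2}\min_{(m,n)\notin P}\big(|m|\alpha+n\pi\big)\sin\alpha\,d\alpha .$$

The spectrum of the disc therefore begins $2,\,2,\,4,\,4,\,3\sqrt3,\,6,\,6,\,2+3\sqrt3$.

**Theorem 3.** *Let $d\ge1$. Consider an ellipsoid with semi-axes $R_1\ge R_2\ge R_3$ and principal lengths $\ell_1\le\ell_2\le\ell_3$. If $R_1/R_3\le1+1/d$, then*
$$\omega_{d^2+2b+e}=a\ell_1+e\ell_2+b\ell_3\qquad(a,b\in\mathbb N,\ e\in\{0,1\},\ a+b+e=d).$$
*For every $d$, the constant $1+1/d$ is optimal.*

In particular, whenever $R_1/R_3\le3/2$, the five widths left undetermined in [A] are
$$(\omega_4,\dots,\omega_8)=(2\ell_1,\ \ell_1+\ell_2,\ \ell_1+\ell_3,\ \ell_2+\ell_3,\ 2\ell_3).$$
For triaxial ellipsoids outside the range of Theorem 3, I do not obtain a closed form for the min-max value in Theorem 1.

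### Method

Crofton's formula replaces the metric by a weighted system of closed curves. We define widths for such systems and prove that they are invariant under the third Reidemeister move. We then deform the curves into positions where sharp upper and lower bounds can be proved.

The upper bound combines the polynomial sweepouts of Gromov and Guth [G] with a separation of scales in the style of Viro's patchworking. The lower bound uses sign-variation ideas from total positivity. The form of Theorem 2 was suggested by the ECH capacities of toric domains [H, CCFHR, FRV]. Part (a) also resembles Sun's formula for flat tori. The proofs use none of these results, and no min-max regularity theory.

## 2. Conventions

Fix $p\ge1$. A *parameter space* is a finite $p$-dimensional simplicial complex $\mathcal X$ with a free simplicial involution $\xi\mapsto-\xi$, such that the class of the double cover in $H^1(\mathcal X/\pm;\mathbb Z_2)$ has nonzero $p$-th power. Equivariant maps are called *odd*. There is no continuous odd map from $\mathcal X$ to $\mathbb R^p\setminus\{0\}$, or to a free complex of dimension less than $p$.

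For an even function $\Phi$ on a space with involution, put $w_p(\Phi)=\inf\sup\Phi\circ u$. The infimum is over continuous odd maps $u$ from parameter spaces. Each such map into $\mathbb S$ uses only finitely many coordinates.

Passing to the double cover of the cycle space and restricting to $p$-skeleta, the usual definition of $\omega_p$ reads as follows. A *sweepout* is an $L^1$-continuous family of finite-perimeter sets $E(\xi)$ on a parameter space, with $E(-\xi)=E(\xi)^c$ and no concentration of mass. Then $\omega_p$ is the infimum of $\sup_\xi\operatorname{Per}E(\xi)$ over sweepouts. On a disc, perimeter is relative perimeter.

We use two approximation theorems.

- The widths can be computed with sweepouts whose boundaries are continuous in the mass norm, and such families never concentrate mass [LMN, Corollary 2.13 and Lemma 2.7].
- A finite partition of a planar Lipschitz domain into finite-perimeter sets can be approximated in $L^1$ by polygonal partitions, with convergence of the interface lengths [BCG]. This transfers to geodesic polygons on a Riemannian sphere: make the partition constant on a tiny disc and use a chart on its complement.

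**Patching.** Suppose each $\xi_0\in\mathcal X$ is assigned, equivariantly, a neighbourhood $U_{\xi_0}$ and a vector $\alpha^{\xi_0}$. A symmetric partition of unity gives a continuous odd map whose value at $\xi$ is a convex combination of vectors $\alpha^{\xi_0}$ with $\xi\in U_{\xi_0}$.

**Colourings.** A *colouring* of a finite set $V$ is an element $\sigma\in\{\pm1\}^V$. It is a *completion* of $u\in\mathbb R^V$ if $\sigma_vu_v\ge0$ for all $v$. An even function $\Phi$ of colourings is extended to $\mathbb R^V$ by taking the maximum over completions.

If a nonzero polynomial of degree at most $n$ is evaluated at an increasing sequence of points, every completion of the resulting vector has at most $n$ sign changes.

**Lemma 2.1.** *Let $u:\mathcal X\to\mathbb R^V$ be continuous and odd, with $\Phi\circ u\le L$. We can perturb $u$, keeping these properties, so that at most $p$ coordinates vanish at each point. After subdividing $\mathcal X$, there is an odd assignment of vectors $\sigma_\tau\in\{0,\pm1\}^V$ to its simplices such that:*

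1. *$\sigma_\tau$ has at most $p$ zeros, and $\Phi(\sigma_\tau)\le L$;*
2. *if $\tau\subset\tau'$, then $\sigma_\tau=\sigma_{\tau'}$ wherever $\sigma_{\tau'}\ne0$.*

*Proof.* The set $\{\Phi\le L\}$ is open, so we may take $u$ piecewise linear and in general position. Each point has a neighbourhood on which its nonzero coordinates keep their signs. Subdivide until each closed simplex lies in such a neighbourhood. Let $\sigma_\tau$ record the signs of the coordinates that vanish nowhere on $\tau$, and put $0$ for the others. ∎

We write $\lambda_\tau(\xi)$ for the coordinates of $\xi$ in the barycentric subdivision. The simplices with $\lambda_\tau(\xi)>0$ form a chain, with smallest member $\tau^-(\xi)$ and largest member $\tau^+(\xi)$.

## 3. Widths of curve diagrams

A *diagram* $W$ is a finite system of smooth immersed closed curves in $S^2$, each with a positive weight, whose only singularities are transverse double points. These points are its *vertices*. For a colouring $\sigma$ of the vertices, let $\operatorname{cut}_W(\sigma)$ be the total weight of the edges whose ends have different colours.

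The *cable* $W^N$ replaces each curve by $N$ close parallel copies, each carrying $1/N$ of its weight. Define
$$\omega_p(W)=\liminf_{N\to\infty}w_p(\operatorname{cut}_{W^N}).$$

We may add two-valent marked points to $W$, repeated on every copy, without changing $\omega_p(W)$. Indeed, deleting them does not increase the cut. Conversely, for a map as in Lemma 2.1, copying the value of an adjacent vertex increases the cut by $O(1/N)$.

A *triangle move*, or third Reidemeister move, passes one strand across the crossing of two others.

**Proposition 3.1.** *If $W'$ is obtained from $W$ by a triangle move, then $\omega_p(W')=\omega_p(W)$.*

*Proof.* By scaling, assume that all weights are at most $1$. Call the three strands $\alpha,\beta,\gamma$. Orient $\alpha$ and $\beta$ from $\gamma$ towards their crossing, and mark the six ends leaving the triangle.

Fix $N$ and take $M$ large. In $W^{NM}$ each double point of $W^N$ becomes an $M\times M$ *block*. Order each block lexicographically. For the $N^2$ blocks at $\alpha\cap\beta$, do this compatibly with the orientations. Write $\operatorname{var}_B(\sigma)$ for the number of sign changes of $\sigma$ in the ordered block $B$.

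**Step 1.** We claim that, uniformly in $M$,
$$w_p\Big(\operatorname{cut}_{W^{NM}}+\frac8N\sum_B\operatorname{var}_B\Big)\le w_p(\operatorname{cut}_{W^N})+O(1/N).\tag{1}$$
Take a nearly optimal map $u$ for $W^N$ with at most $p$ zeros at each point. By general position, there is a continuous odd map $\xi\mapsto r_\xi$ into the nonzero polynomials of degree at most $p$.

Give the $s$-th vertex of the block over $v$ the value $u_v(\xi)+\delta s\,r_\xi(s)$, and copy the values at marked points. The polynomial in $s$ is nonzero, so every completion has at most $p+1$ changes in each block. For small $\delta$, all but at most $p$ blocks and groups of marked points have the constant nonzero sign of $u_v(\xi)$. Each exception costs $O(1/N)$. This proves (1).

**Step 2.** Move the whole cable of $\gamma$ across the $N^2$ blocks, one at a time. At each step let $\Phi$ be the current cut plus $\frac8N\sum\operatorname{var}_B$, summed over the blocks not yet crossed. Let $\Phi'$ be the corresponding function after the step. We show that
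$$w_p(\Phi')\le w_p(\Phi)+o(1)\qquad(M\to\infty,\ N\text{ fixed}).\tag{2}$$

Let $B$ be the block being crossed. Call the $2M$ strands through it *lanes*. On each of the $NM$ copies of $\gamma$, the $2M$ consecutive crossings with the lanes form a *bar*. Before the step, each lane passes through the bars and then through $B$. Afterwards it passes through a new block and then through new bars.

Place the following on the real line in order: the vertices of the new block, the vertices of the new bars (bar by bar), and the vertices of the old block $B$.

Apply Lemma 2.1 to a nearly optimal map for $\Phi$. For each simplex $\tau$, form a word of signs. First list the signs of those old bars on which $\sigma_\tau$ is constant and nonzero. Then list the nonzero signs of $\sigma_\tau$ in $B$. Let $n_\tau$ be the number of changes in this word.

Choose, oddly in $\tau$, a polynomial $q_\tau$ of degree at most $n_\tau$ that has these strict signs on the corresponding new bars and at the corresponding points of $B$.

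At the parameter $\xi$, give the new vertices the values of $q=\sum\lambda_\tau(\xi)q_\tau$. Give all other vertices the values of $\sum\lambda_\tau(\xi)\sigma_\tau$. This is a continuous odd map. The polynomial $q$ has every sign prescribed for $\tau^+=\tau^+(\xi)$, including at least one in $B$, since $M^2>p$. Its degree is at most $n:=n_{\tau^-(\xi)}$.

Let $\sigma'$ be any completion of the new vector. Choose a completion $\sigma$ of $\sigma_{\tau^-(\xi)}$ that agrees with $\sigma'$ at the unchanged vertices. Put $b=\operatorname{var}_B(\sigma)$.

*Lanes.* Let $f$ and $g$ be the colours on a lane just before and just after the modified region, and let $z$ be its new sequence of colours inside the region.

Suppose first that $b=0$, and that $B$ has colour $s$. The sequence $(z,s)$ has at most $n$ changes. The word of $\tau^-$ has exactly $n$ changes and ends in $s$. By parity, $(f,z,s)$ has no more changes than $(f,\text{word})$. Hence $(f,z,g)$ has no more changes than the old lane.

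If $b>0$, the old lane has at least $n-1-b$ changes, and the new one has at most $n+2$. The increase is at most $b+3\le4b$.

The lanes have total weight at most $2/N$. In both cases, their increase is paid for by the term $8b/N$ that is removed from $\Phi$.

*Bars.* Suppose a new bar has a single colour, and that this colour occurs in the old bar. Then the count on that copy of $\gamma$ does not increase. Every other bar either contains a change of $\sigma'$, or its old version contains a zero of $\sigma_{\tau^+}$. The new bars contain at most $n$ changes in all, and each exceptional bar gains at most two more at its ends. So the total increase is at most $(3n+2p)/(NM)$.

Finally, the old lanes and the term $8b/N$ give $\Phi(\sigma)\ge c_0(n-1)/N$, where $c_0>0$ depends only on the weights. Thus $n$ is bounded independently of $M$, and (2) follows.

After $N^2$ steps we reach $(W')^{NM}$. Letting $M\to\infty$ gives $\omega_p(W')\le w_p(\operatorname{cut}_{W^N})+O(1/N)$. Hence $\omega_p(W')\le\omega_p(W)$, and symmetry gives equality. ∎

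A generic homotopy of immersed curve systems without tangencies consists of isotopies and triangle moves. Therefore **$\omega_p(W)$ is invariant under homotopies without tangencies.**

## 4. Comparison with Riemannian widths

Let $g$ be a smooth metric on $S^2$. In this section $C$ denotes constants depending only on $g$ and $p$, and polygons have geodesic sides.

**Lemma 4.1.** *Suppose the vertices of a parameter space are labelled oddly by polygons $E_v$ of perimeter at most $L$. Suppose that, for adjacent $v$ and $v'$, the set $E_v\triangle E_{v'}$ has perimeter and area at most $\delta$, where $\delta$ is small. Then there is a sweepout with perimeters at most $L+C\delta$.*

*Its members are polygons with a bounded number of sides. These sides lie on finitely many fixed segments and on at most $p$ moving segments, each rotating about one of finitely many fixed points.*

*Proof.* Fix a geodesic triangulation. Sweep its triangles one at a time, each by segments issuing from a vertex. This gives an increasing family of polygons $H_t$, $0\le t\le1$, from $\emptyset$ to $S^2$.

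Order the vertices of $\mathcal X/\pm$. For $\xi=\sum\lambda_lv_l$, written in this order, put $t_l=\lambda_0+\dots+\lambda_l$, $t_{-1}=0$ and
$$E(\xi)=\bigcup_lE_{v_l}\cap(H_{t_l}\setminus H_{t_{l-1}}).$$
This family is continuous and odd.

Each $E_{v_l}\triangle E_{v_0}$ is covered by the small discs bounded by its boundary loops, whose diameters sum to at most $C\delta$. It therefore meets $\partial H_t$ in length at most $C\delta$. The perimeter bound follows. The bound on the number of sides excludes concentration of mass. ∎

Fix $r_0$ much smaller than the convexity radius. Call a diagram of closed geodesics *$\eta$-Crofton* if the following holds: for every geodesic segment of length at most $r_0$ that is not contained in one of the curves, the weighted number of intersections differs from the length by at most $\eta$.

**Proposition 4.2.** *If $W_K$ is $\eta_K$-Crofton and $\eta_K\to0$, then $\omega_p(W_K)\to\omega_p(S^2,g)$.*

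*Proof.* **The upper limit.** Let $L>\omega_p(S^2,g)$ and $\delta>0$. Restrict a nearly optimal mass-continuous sweepout to the vertices of a fine subdivision. Approximate the partition generated by these finitely many sets by a polygonal partition. Lemma 4.1 gives a polygonal sweepout $E(\xi)$ with perimeters at most $L+C\delta$ and at most $C'$ sides, where $C'$ is independent of $K$.

For a given $K$, perturb the construction slightly so that no fixed segment lies along $W_K$ and no centre of rotation lies on $W_K$. The sides are then uniformly transverse to $W_K$. A sufficiently thin cable $W_K^N$ crosses each side with total weight at most its length plus $C\eta_K$.

Choose the cable generically, with no vertex on a fixed segment and no two vertices on one moving segment. Let $u_v(\xi)$ be the mean of $2\cdot1_{E(\xi)}-1$ over a tiny disc about the vertex $v$. This map is continuous and odd, and at most $p$ of the discs meet $\partial E(\xi)$. Hence
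$$\operatorname{cut}u(\xi)\le L+C\delta+CC'\eta_K+O(1/N).$$
This gives $\limsup\omega_p(W_K)\le\omega_p(S^2,g)$.

**The lower limit.** Let $W$ be $\eta$-Crofton and consider a thin cable $W^N$. We first note:

(∗) A path in a ball of radius $r_0/2$, with endpoints at distance $d$, crosses the cable with total weight at least $d-5\eta$.

Indeed, every chord of $W$ in a slightly larger convex ball that crosses the segment between the endpoints separates them. So do its copies, unless the chord passes very near an endpoint. At most two chords pass very near each endpoint, and each has weight at most $\eta$.

By (∗), the faces of the cable have diameter at most $C\eta$. No closed geodesic lies in a small disc, so the cable is connected and its faces are discs.

Suppose $w_p(\operatorname{cut}_{W^N})<L$. Lemma 2.1 labels the vertices of a parameter space oddly by colourings of cut at most $L$, with adjacent labels differing in at most $p$ places. Fix $r\ll r_0$ and assume $\eta\ll r$. We convert each colouring into a polygon by three local operations. The second is a version of Birkhoff's curve shortening. Only finitely many colourings occur, so we may assume general position throughout.

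1. In each face, join the midpoints of the cut edges in pairs by disjoint arcs, using a rule that depends only on that set of edges. The resulting curves bound a set $E$ containing exactly the positive vertices. They cross the cable with total weight at most $L$.

2. Fix a finite cover by balls $D_l$ of radius $r$, and let $2D_l$ be their doubles. Mark the endpoints of every arc component of $\partial E\cap2D_l$ that meets $D_l$. By (∗), the number of marks is bounded by a constant $C(r,L)$. Every arc between consecutive marks, and every unmarked loop, lies in some $2D_l$. Replace each such arc by the geodesic segment with the same ends, and delete the unmarked loops. Each time, change $E$ modulo $2$ by the region enclosed within $2D_l$. By (∗), the resulting polygon $E'$ has perimeter at most $L+5C(r,L)\eta$.

3. Fix a geodesic triangulation by uniformly shaped triangles of diameter comparable to $r$. In each triangle, replace $\partial E'$ by a shortest system of chords pairing its points on the boundary of the triangle. Make this choice depend only on those points. The total length does not increase, and the chords in one triangle have total length at most $Cr$.

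These operations commute with complementation. Changing one colour changes the result only within distance $Cr$ of that vertex, and hence in at most $C$ triangles. So the new labels satisfy Lemma 4.1 with $\delta=Cr$, and
$$\omega_p(S^2,g)\le L+5C(r,L)\eta+Cr .$$
Let $\eta\to0$ and then $r\to0$. ∎

## 5. The diagrams of an integrable sphere

Until §8, the surface is either a triaxial ellipsoid or a real-analytic sphere of revolution. In the second case we assume that $\rho$ has exactly one critical point, and that $-\rho\rho''\notin\{0,1\}$ there.

### Bands

We recall the classical descriptions of the geodesics due to Clairaut and Jacobi; see [K, §3.5] for the ellipsoid.

A *band* is an annulus $\{|x|<x_0\}\times\mathbb R/4y_0\mathbb Z$ with metric
$$(U(x)+V(y))(dx^2+dy^2).$$
Here $V\ge0$. The function $U>0$ tends to $0$ at both ends, and its only critical point is a nondegenerate maximum at $0$. The circle $x=0$ is the *core*.

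A sphere of revolution minus its poles is one band, with $U=\rho^2$, $V=0$, $x_0=\infty$ and $y_0=\pi/2$.

On an ellipsoid, take elliptic coordinates $s_+\in[R_2^2,R_1^2]$ and $s_-\in[R_3^2,R_2^2]$. Put
$$dx^2=\tfrac14F(s_+)ds_+^2,\quad dy^2=\tfrac14F(s_-)ds_-^2,\quad U=s_+-R_2^2,\quad V=R_2^2-s_- .$$
The ellipsoid is the quotient of $\mathbb R/4x_0\mathbb Z\times\mathbb R/4y_0\mathbb Z$ by $(x,y)\mapsto(2x_0-x,2y_0-y)$, with $U$ and $V$ maximal at $0$. It has two bands.

- The first is $|x|<x_0$. Its core is the shortest principal ellipse.
- The second is $|y|<y_0$. Its core is the longest principal ellipse.

The cores cross at two points $O,O'$. Statements about a band apply to the second band with $(x,U)$ and $(y,V)$ interchanged. The principal lengths are
$$\ell_1=I_-(R_1^2),\qquad \ell_2=T,\qquad \ell_3=I_+(R_3^2).\tag{3}$$

For $0<\chi<U(0)$, a band contains a family of geodesics satisfying
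$$(dx/dy)^2=\frac{U(x)-\chi}{V(y)+\chi}.$$
We call this family a *torus*. Larger values of $\chi$ give tori lying further *inside*. These families contain almost every unoriented geodesic.

The action $2\int\sqrt{(U-\chi)_+}\,dx$ is the variable $t$ of §1 in the first band, and is $T-t$ in the second. The geodesics of the torus $t$ are the graphs
$$x=\psi_t\big(\nu(t)\theta_t(y)+\varphi\big),\qquad\varphi\in\mathbb R/2\pi\mathbb Z .$$
Here $\theta_t$ is the angular coordinate with $d\theta_t$ proportional to $dy/\sqrt{V+\chi}$. The function $\psi_t$ is $2\pi$-periodic. It has exactly two critical points, both nondegenerate: a positive maximum at $0$ and a negative minimum at $\pi$. A *strand* is the part of such a graph over one period of $y$.

**Lemma 5.1.** *The function $\nu$ is continuous and positive on $[0,T]$. It is analytic and nonconstant on the open interval belonging to each band. On an ellipsoid, $R_3/R_1\le\nu\le1$ on $[0,T_1]$, and $1\le\nu\le R_1/R_3$ on $[T_1,T]$.*

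*Proof.* The function $\nu$ is a ratio of period integrals, so it is analytic. On a sphere of revolution its limits are $\sqrt{-\rho\rho''}$ at the equator and $1$ at the meridians. These differ by assumption.

On an ellipsoid, let $\kappa>R_2^2$ and consider the measure
$$\Big|(\kappa-s)\prod_i(R_i^2-s)\Big|^{-1/2}ds .$$
It gives equal mass to $[R_3^2,R_2^2]$ and $[\kappa,R_1^2]$, because a Möbius involution permuting the four roots exchanges these intervals. So $\nu$ is the mean of $\sqrt s$ on the first interval divided by its mean on the second. Hence $R_3/R_1\le\nu<1$.

Both means converge as $\kappa\uparrow R_1^2$. As $\kappa\downarrow R_2^2$, both normalized measures concentrate at $R_2^2$, so $\nu\to1$. The second band is symmetric. ∎

### Approximating diagrams

Divide the $t$-interval of each band into $K+1$ equal parts. In the $k$-th part, of length $\delta_k$, choose an interior point $t_k$ such that $\nu_k=\nu(t_k)$ is rational with reduced denominator $q_k>K$.

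Let $M$ be a large common multiple of the $q_k$. In the torus $t_k$ take the $M$ strands with $\varphi\in\varphi_k+\frac{2\pi}M\mathbb Z$, each with weight $\delta_k/(2M)$. They form $M/q_k$ closed geodesics. At most two strands of one torus pass through any point. So for generic $\varphi_k$ we obtain a diagram $W_K$.

On a section $y=\text{const}$, the invariant area form is $dt\,d\varphi/2\pi$. Crofton's formula therefore reads
$$\operatorname{length}(\gamma)=\frac1{4\pi}\int_0^T\!\!\int_0^{2\pi}\#\big(\gamma\cap\operatorname{strand}(t,\varphi)\big)\,d\varphi\,dt .$$
Our weights form a Riemann sum for this measure. If $M=M(K)$ grows fast enough, the corresponding measures on the unit tangent bundle converge weakly to the suitably normalized Liouville measure.

For a short segment, the intersection count is a fixed multiple of the measure of the vectors whose geodesics meet the segment within a fixed short time. These sets have null boundary and vary continuously over the compact family of short segments, points included. The counts therefore converge uniformly. By Proposition 4.2,
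$$\omega_p(W_K)\longrightarrow\omega_p(S^2,g).\tag{4}$$

**Lemma 5.2.** *For each chosen torus, fix a number $h_k\in(-1,1)$ and any positively oriented angular coordinate $\theta_k$ on the core. Then $\omega_p(W_K)$ is unchanged if the strands are replaced by*
$$x=\varepsilon_k\big(\cos(\nu_k\theta_k(y)+\varphi)+h_k\big),\qquad \varphi\in\varphi_k+\tfrac{2\pi}M\mathbb Z,\tag{5}$$
*provided that the amplitudes $\varepsilon_k$ are sufficiently small and decrease sufficiently fast towards the inside of each band. Any triple points are removed by a small perturbation.*

*Proof.* First multiply the $x$-coordinate of each torus by a factor $\varepsilon\le1$. Decrease these factors continuously from $1$, keeping inner factors no larger than outer ones. At $(x,y)$ the squared slope is
$$\varepsilon^2\,\frac{U(x/\varepsilon)-\chi}{V(y)+\chi}.$$
This is nondecreasing in $\varepsilon$ and strictly decreasing in $\chi$. So different tori of a band never become tangent. Where the bands overlap, $(dx/dy)^2$ stays below $U/V$ for the first band and above $U/V$ for the second. So no tangencies arise between bands.

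Next interpolate linearly from $\psi_{t_k}$ to $\cos+h_k$, and from the old angular coordinate to the new one. Each intermediate profile $\psi$ has the same two nondegenerate critical points. Thus $(\psi,\psi')$ is an embedding of the circle, and distinct strands of one torus are never tangent.

Also $(\psi,\psi')\ne(0,0)$, so the strands stay transverse to the core. Once the amplitudes are sufficiently separated, they stay transverse to all tori further inside. Curves of different bands remain transverse because they are $C^1$-close to the two cores. Proposition 3.1 now applies. ∎

## 6. The upper bound

**Proposition 6.1.** $\limsup_K\omega_p(W_K)\le w_p(\mathcal L)$.

*Proof.* Let $u:\mathcal X\to\mathbb S$ be continuous and odd, with $\mathcal L\circ u\le L$. It is supported in a finite set $\mathbb B\subset\mathbb L$. Take $K$ larger than all coordinates of points of $\mathbb B$.

Use (5) with $h_k=0$, and with $\theta_k=\theta=\pi y/2y_0$ in the first band and the symmetric choice in the second. On the ellipsoid define
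$$X=\sin\frac{\pi x}{2x_0},\qquad Z=\sin\frac{\pi y}{2y_0},\qquad Y=\cos\frac{\pi x}{2x_0}\cos\frac{\pi y}{2y_0}.$$
On the band of a sphere of revolution take $X=x$, $Z=\sin y$ and $Y=\cos y$. For $z=(2a+e,2b+e)\in\mathbb B$ put $f_z=X^aZ^bY^e$. Define its *size* on the $k$-th torus by $s_k(z)=\varepsilon_k^a$ in the first band and $s_k(z)=\varepsilon_k^b$ in the second.

**Counting zeros.** Consider a curve of the $k$-th torus in the first band, parametrized by $\theta\in\mathbb R/2\pi q_k\mathbb Z$. As $\varepsilon_k\to0$, the function $f_z/s_k(z)$ converges smoothly to a nonzero multiple of
$$\cos^a(\nu_k\theta+\varphi)\,\sin^b\theta\,\cos^e\theta .$$
Its top frequency is $\nu_ka+b+e=c(z;t_k)$.

These limits are linearly independent over $\mathbb R$. Indeed, since $q_k>K$, the top frequency determines $(a,b+e)$. The at most two functions with given $(a,b+e)$ have leading Fourier coefficients with non-real ratio.

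A nonzero combination with frequencies at most $D$ has at most $2Dq_k$ zeros, counted with multiplicity. By Rolle's theorem this bound is stable under small smooth perturbations. It therefore also bounds the sign changes of any completion of sampled values. The second band is symmetric.

By compactness there is $\delta_0>0$, independent of the small amplitudes, with the following property. Suppose $\alpha\in\mathbb R^{\mathbb B}\setminus\{0\}$ satisfies
$$\sum_{z:\,c(z;t_k)>D}|\alpha_z|s_k(z)\le\delta_0\sum_z|\alpha_z|s_k(z).\tag{6}$$
Evaluate $\sum\alpha_zf_z$ at the vertices of a sufficiently thin cable. Then the $k$-th torus contributes at most
$$\frac M{q_k}\cdot\frac{\delta_k}{2M}\cdot2Dq_k=\delta_kD$$
to the cut.

**Choosing coefficients.** Fix $v\in\mathbb S$ supported in $\mathbb B$, and put $z_k=z_v(t_k)$. We construct $\alpha\ne0$, supported in $\operatorname{supp}v$ and with the signs of $v$, that satisfies (6) with $D=c(z_k;t_k)$ for every $k$.

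Modify the sequence $(z_k)$ in three steps.

1. Replace $z_k$ by the first of $z_1,\dots,z_k$ with least $j$-coordinate. Now, whenever the sequence changes, $i$ increases and $j$ decreases.
2. In the first band, replace each term by the last term in that band with the same $a$.
3. In the second band, replace each term by the first term in that band with the same $b$.

No step increases any $c(z_k;t_k)$. Call the resulting sequence $(\hat z_k)$.

At each change $\hat z_k\ne\hat z_{k+1}$ we have $\Delta a\ge0\ge\Delta b$, and these are not both zero. Within the first band $\Delta a>0$, and within the second $\Delta b<0$. The amplitudes increase rapidly with $k$ in the first band and decrease rapidly in the second. Hence
$$d_l=\log\big(s_l(\hat z_{k+1})/s_l(\hat z_k)\big)$$
is nondecreasing in $l$, and $d_{k+1}-d_k$ is as large as we please, uniformly in $v$.

Support $\alpha$ on the values of $\hat z$. At each change set $|\alpha_{\hat z_{k+1}}/\alpha_{\hat z_k}|=\exp(-(d_k+d_{k+1})/2)$. Then, on each torus $k$, the term $\hat z_k$ dominates all the others by an arbitrarily large factor. This gives (6).

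**Patching.** Fix $\epsilon>0$. For each $\xi_0$ take the vector $\alpha^{\xi_0}$ constructed from $u(\xi_0)$. Let $U_{\xi_0}$ be a neighbourhood on which $u$ stays within $\ell^1$-distance $\epsilon$ of $u(\xi_0)$, and on which the nonzero coordinates of $u(\xi_0)$ keep their signs. Patch these vectors to obtain $\alpha(\xi)$.

The vectors combined at $\xi$ lie in one closed orthant, on which (6) is linear. So $\alpha(\xi)\ne0$, and it satisfies (6) with $D$ equal to the largest of the values $c(z_{u(\xi_0)}(t_k);t_k)$ involved. This equals $c(z_{u(\xi)}(t_k);t_k)$ unless $t_k$ is within $\epsilon$ of $0$, of $T$, or of a jump of $z_{u(\xi)}$.

Summing over $k$ gives, for every $N$,
$$w_p(\operatorname{cut}_{W^N})\le L+C\epsilon+o(1)\qquad(K\to\infty).$$
Here $W$ is the deformed diagram, and $C$ depends only on $\mathbb B$ and $\nu$. By Lemma 5.2, the proposition follows. ∎

## 7. The lower bound

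**Proposition 7.1.** $w_p(\mathcal L)\le\liminf_K\omega_p(W_K)$.

We turn a family of colourings into an odd map to $\mathbb S$. For a sphere of revolution, everything concerning the second band is omitted.

### 7.1 Rows and columns

In (5), a *dip* is a maximal interval over which a curve has $x\le0$. Take $h_k$ so close to $1$ that the $M\nu_k$ dips of the $k$-th torus are disjoint.

Choose $\theta_k$ so that these dips lie in one short arc of the core. Take these arcs pairwise disjoint and away from $O$ and $O'$. In the second band, put all the arcs on the half of the core that lies on the positive side of the first core. Order them from the outermost torus to the innermost, going from $O$ to $O'$.

Choose the amplitudes sufficiently separated, and pass to a thin $N$-cable.

At each $y$, sort the $MN$ strands of a torus by height. The $l$-th lowest points form a closed path in the diagram. The paths with $l>N$ are the *rows* of the torus. They lie in $x>0$, above all tori further inside.

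Next to each dip, the curve has two arcs on which $0\le x\le3\varepsilon'$, where $\varepsilon'$ is the amplitude of the next torus inside. The copies of these arcs are the *columns* of the torus. They lie in the $N$ discarded paths, so all rows and columns are edge-disjoint. Each column crosses, exactly once, every row of every torus further inside its band.

A *stage* is a pair of consecutive tori in a band. It consists of the rows of the inner torus and the columns of the outer one. From now on, $k$ numbers the stages in order of increasing $t$. Thus $k=1,\dots,K$ runs outwards through the first band, and $k=K+1,\dots,2K$ runs inwards through the second. Divide each band's $t$-interval into $K$ equal intervals $\Delta_k$ accordingly.

We give the paths the following roles.

| | tests | probes |
|---|---|---|
| first band | rows | columns |
| second band | columns | rows |

Number the tests $r=1,2,\dots$: first the rows of the first band by height, then the columns of the second band from $O$ to $O'$. The stage $k(r)$ of test $r$ is nondecreasing in $r$. A probe of stage $k$ crosses all tests of stages at most $k$, in order.

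A row of the second band crosses the tests of the first band twice. It crosses them in increasing order near $O$. After its crossings with the second-band tests, it crosses them in decreasing order near $O'$. We call these two pieces its *halves*.

The probes cross all first-band rows in the same cyclic order. Assign angles $\vartheta\in\mathbb R/2\pi\mathbb Z$ to the first-band columns and to the halves, respecting this order. We can arrange that the halves of each row have angles $\vartheta$ at $O$ and $-\vartheta$ at $O'$, with $\pi/3<\vartheta<2\pi/3$. We call $\vartheta$ the angle of that row.

### 7.2 Levels

Suppose this cable has $w_p(\operatorname{cut})<L$, and take $\sigma_\tau$ from Lemma 2.1. A row or column is *clear* for $\tau$ if $\sigma_\tau$ has no zero on it. All but at most $2p$ of them are clear.

On a clear path, count sign changes only along its test–probe crossings. A row with $2m$ cyclic changes has *level* $2m$. A column or half with $n$ changes has *level* $2n+1$. Define:

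- $j_k(\tau)$ to be the least level of a clear test of stage $k$;
- $i_k(\tau)$ to be the least level of a clear probe of stage at least $k$, where for $k\le K$ the halves of clear second-band rows also compete.

Both numbers are nondecreasing in $\tau$, and $i_k$ is nondecreasing in $k$.

Consider a stage whose outer torus has rotation number $\nu'$, and put $\delta=K|\Delta_k|/(K+1)$. Its rows have total weight $(1-1/M)\delta/2$, and its columns have total weight $\nu'\delta$. The paths are edge-disjoint, and $\nu$ is continuous and positive. Hence, for $N$ large,
$$\sum_k\int_{\Delta_k}c\big(i_k(\tau),j_k(\tau);t\big)\,dt\le(1+o(1))L\qquad(K\to\infty),\tag{7}$$
uniformly in $\tau$.

The main step is the following.

**Lemma 7.2.** *There is a continuous odd map $v:\mathcal X\to\mathbb R^{\mathbb L}$, using finitely many coordinates, with this property. For every $\xi$ and $k$, the vector $v(\xi)$ has a nonzero coordinate in the rectangle $i\le i_k(\tau^+(\xi))$, $j\le j_k(\tau^+(\xi))$.*

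### 7.3 Realizing a sign sequence

Let $r$ run through an interval of integers ending at $r_1$. Suppose $\gamma_{r,l}\ge0$ and $\gamma_{r+1,l}\ge100\gamma_{r,l}$. Put $\Gamma_{r,a}=\prod_{l=1}^a\gamma_{r,l}$. Let $(s_r)$ be a sequence of signs with at most $n$ changes, and assume $\Gamma_{r_1,n}>0$.

Let $h(r)$ be $n$ minus the number of changes in $s_r,\dots,s_{r_1}$. Let $r_*$ be the least index such that $\Gamma_{r,h(r)}>0$ for all $r\ge r_*$. Put $q_a=0$ for $a\notin[h(r_*),n]$, and define
$$q_{h(r_*)}=s_{r_*},\qquad q_a=-10\,q_{a-1}/\gamma_{r(a),a}\quad(h(r_*)<a\le n),\tag{8}$$
where $r(a)$ is the first index with $h(r)=a$. Then:

**(R1)** For $r\ge r_*$, the terms $|q_a|\Gamma_{r,a}$ grow by a factor at least $10$ at each step up to $a=h(r)$. After that they decay by a factor at least $10$. The largest term is nonzero, and $q_{h(r)}$ has sign $s_r$.

**(R2)** For $r<r_*$ we have $\Gamma_{r,h(r_*)}=0$, so all terms vanish.

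**(R3)** If $\Gamma_{r,n}>0$, then $r\ge r_*$.

For (R1), the ratio of consecutive terms is $10\gamma_{r,a}/\gamma_{r(a),a}$. For (R2), use $\Gamma_{r_*-1,h(r_*-1)}=0$ and $h(r_*-1)\le h(r_*)$. Statement (R3) follows from the monotonicity of $\Gamma$ in $r$.

In (R1) the other terms total at most $2/9$ of the largest. So $\sum_a q_a\Gamma_{r,a}$ has sign $s_r$, even if each term is changed by up to $20\%$.

### 7.4 Proof of Lemma 7.2

Put
$$w_{k,l}(\xi)=\sum_{\tau:\ i_k(\tau)\ge l}\lambda_\tau(\xi),\qquad\mu_l=w_{K+1,l}.$$
If there is no second band, put $\mu_l=1$. The numbers $w_{k,l}$ are nondecreasing in $k$. Define
$$\beta_{r,l}=\begin{cases}\mu_l,&k(r)\le K\text{ and }l\text{ odd},\\100^r\,w_{k(r),l},&\text{otherwise},\end{cases}\qquad B_{r,i}=\prod_{l=1}^i\beta_{r,l}.$$
These are continuous even functions of $\xi$, and
$$B_{r,i}(\xi)>0\iff i\le i_{k(r)}(\tau^+(\xi)).\tag{9}$$
To check (9) in the first band, note that $i_k\le i_{K+1}$. Equality holds if $i_k$ is even, because only second-band rows give even probe levels.

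Put $e_{2b}(\vartheta)=\cos^b\vartheta$ and $e_{2b+1}(\vartheta)=\sin\vartheta\cos^b\vartheta$. For each $\tau$ and $k$, choose a clear test $r(\tau,k)$ of stage $k$ and level $j_k(\tau)$. Choose coefficients $g_j(\tau,k)$, vanishing for $j>j_k(\tau)$, as follows.

- If the test is a row of level $2m$, choose a trigonometric polynomial $g=\sum_{j\le2m}g_je_j$ that has the sign of each crossing at the corresponding angle. This is possible because $e_0,\dots,e_{2m}$ span the trigonometric polynomials of degree at most $m$.
- If the test is a column of level $2n+1$, choose a polynomial $f=\sum_{b\le n}f_bs^b$ such that $f(\cos\vartheta)$ has the sign of the crossing with the row of angle $\vartheta$. Put $g_{2b}=g_{2b+1}=f_b$.

Make these choices equivariantly. Define continuous odd maps $G_k:\mathcal X\to\mathbb R^{\mathbb L}$ by
$$G_k(\xi)_{ij}=\sum_\tau\lambda_\tau(\xi)\,B_{r(\tau,k),i}(\xi)\,g_j(\tau,k).$$
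By (9), $G_k(\xi)$ is supported in the rectangle of the lemma.

**Claim.** *For each $\xi$ and $k$ there is a vector $v^k$ with $\langle v^k,G_k(\xi)\rangle>0$, and with $\langle v^k,G_l(\xi)\rangle\ge0$ for all $l<k$.*

The claim implies the lemma. For large $A$, the vector $\sum_kA^kv^k$ pairs positively with every $G_k(\xi)$, and it continues to do so near $\xi$. Patching gives a continuous odd $v$ with $\langle v(\xi),G_k(\xi)\rangle>0$ for all $\xi$ and $k$.

*Proof of the claim.* All levels now refer to $\tau^+(\xi)$. Choose a probe or half of level $i_k$ that attains the minimum defining $i_k$, and let $\vartheta$ be its angle. Since it is clear, its signs agree with $\sigma_\tau$ for every $\tau$ with $\lambda_\tau(\xi)>0$.

We take $v^k_{ij}=Q_ie_j(\vartheta)$ for suitable numbers $Q_i$. Suppose that, for the indices $i\le i_K$,
$$Q_{2a}=q_a+q_a',\qquad\mu_{2a+1}Q_{2a+1}=q_a-q_a',\tag{10}$$
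where we impose both equations whenever $2a\le i_K$. Then the pairing of $v^k$ with the vector $(B_{r,i}g_j)$ of a first-band test is
$$g(\vartheta)\sum_aq_aB_{r,2a}+g(-\vartheta)\sum_aq_a'B_{r,2a}.\tag{11}$$
For a second-band test, the pairing is
$$f(\cos\vartheta)\Big(\sum_{i\text{ even}}Q_iB_{r,i}+\sin\vartheta\sum_{i\text{ odd}}Q_iB_{r,i}\Big),\tag{12}$$
and here $\sin\vartheta>0.8$.

We apply §7.3 to first-band tests with $\gamma_{r,a}=\mu_{2a-1}\beta_{r,2a}$, so that $\Gamma_{r,a}=B_{r,2a}$. We apply it to second-band tests with $\gamma=\beta$, so that $\Gamma=B$.

**Case 1: the minimizer is a column or a half.** Then $k\le K$ and $i_k=2n+1$. Apply §7.3 to its signs at the tests of stages at most $k$, obtaining $q$. Put $q'=0$. We can solve (10), because $\mu_{2a+1}>0$ for $a\le n$. By (R1)–(R3) and (9), the pairing (11) is nonnegative for stages at most $k$ and positive for stage $k$.

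**Case 2: the minimizer is a second-band row.** Write $i_k=2m$. Let $n^+$ and $n^-$ be the numbers of changes on its halves at $O$ and $O'$, and put $n=\min(n^+,n^-)$. By definition,
$$i_K\le2n+1.\tag{13}$$

If $k>K$, apply §7.3 with top degree $2m$ to the signs of the row at the second-band tests of stages at most $k$. Call the result $\tilde Q$. Let $s$ be the sign at the first of these tests, and let $h_0$ be the value of $h$ there. Thus these tests account for $2m-h_0$ changes. If $k\le K$, put $h_0=2m$.

Suppose first that $k>K$, and that either $h_0>i_K$ or $r_*$ is not the first second-band test. By (9) and (R2), $\tilde Q$ is then supported in $i>i_K$. Take $Q=\tilde Q$. All first-band pairings vanish, and (12) has the required signs.

In all remaining situations $h_0\le i_K\le2n+1$. On the other hand, counting changes along the row shows that $h_0$ is at least $n^++n^-$ plus the changes at the junctions between the pieces considered. Hence one of the following holds.

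(i) $h_0=2n$. Both halves have $n$ changes, and their outermost signs agree. If $k>K$, these signs equal $s$.

(ii) $h_0=2n+1$, which forces $k>K$. At least one half has $n$ changes and no change at its junction with the second-band tests. Its outermost sign is $s$ if it lies at $O$. It is $-s$ if the half lies at $O'$, because $2m-h_0$ is odd.

In (i), apply §7.3 to the two halves, over all first-band tests and with top degree $n$. This gives $q$ and $q'$. Rescale them by positive factors so that $q_n=q_n'$. In (ii), apply §7.3 only to the indicated half, and set the other sequence to zero.

In both situations, (10) defines $Q_0,\dots,Q_{h_0}$, and all first-band pairings (11) are nonnegative. If $k\le K$, set the remaining $Q_i$ to zero. Since $i_k=2n$, the pairings at stage $k$ are positive, and we are done.

Now let $k>K$. Then $Q_{h_0}$ has sign $s$. Put $Q_i=|Q_{h_0}|\tilde Q_i$ for $i>h_0$.

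*First-band tests.* By (9) and (13), the only new coefficient that can affect them is $Q_{2n+1}$, in situation (i). Every second-band test $r$ has $\beta_{r,2n+1}\ge100\mu_{2n+1}$. So (8) gives $\mu_{2n+1}|Q_{2n+1}|\le|Q_{2n}|/10$. In (10), this amounts to changing $q_n$ and $q_n'$ by at most $10\%$. The signs in (11) are preserved.

*Second-band tests.* For $i\le h_0$, bound $|Q_i|B_{r,i}$ by
$$(|q_a|+|q_a'|)B_{r,2a}\quad(i=2a),\qquad(|q_a|+|q_a'|)B_{r,2a+1}/\mu_{2a+1}\quad(i=2a+1).$$
Equality holds at $i=h_0$. These bounds grow by a factor at least $10$ at each step. From $2a$ to $2a+1$, the factor is $\beta_{r,2a+1}/\mu_{2a+1}\ge100$. From $2a-1$ to $2a$, formula (8) gives the factor $10\beta_{r,2a}/\beta_{r(a),2a}\ge10$ for each half, since $r(a)$ is a first-band test.

So (R1) holds for the entire sequence $Q$. Hence (12) is positive for every chosen second-band test of stage at most $k$. This proves the claim and the lemma. ∎

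### 7.5 Proof of Proposition 7.1

For $t\in\Delta_k$ put $i_\tau(t)=i_k(\tau)$ and $j_\tau(t)=\min_{l\le k}j_l(\tau)$. The rectangles $[0,i_\tau(t)]\times[0,j_\tau(t)]$ increase with $\tau$. Since $i_k$ is nondecreasing in $k$, each rectangle of $\tau^+(\xi)$ contains a nonzero coordinate of $v(\xi)$.

For small $\epsilon>0$, let $\tau_\epsilon(\xi)$ be the largest simplex with $\lambda_\tau(\xi)\ge\epsilon$. We claim that $\epsilon$ can be chosen so that, for every $\xi$, each rectangle of $\tau_\epsilon(\xi)$ contains a coordinate with $|v_{ij}(\xi)|\ge\epsilon$. Otherwise, take counterexamples $\xi_l\to\xi$ with $\epsilon_l\to0$. For large $l$ we have $\tau_{\epsilon_l}(\xi_l)\supset\tau^+(\xi)$, and the continuity of $v$ gives a contradiction.

For $0<t<T$ put
$$j^\xi(t)=\max\{j_\tau(t):\lambda_\tau(\xi)>\epsilon t/T\}.$$
Let $z^\xi(t)$ be the first $(i,j)\in\mathbb L$ such that
$$j\le j^\xi(t)\qquad\text{and}\qquad|v_{ij}(\xi)|>\epsilon t/T .$$
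By the choice of $\epsilon$, such a point exists, and $z^\xi(t)$ lies in the rectangle of $\tau^+(\xi)$ at $t$. The set of eligible points shrinks as $t$ increases, so $z^\xi$ is nondecreasing.

Define
$$u(\xi)_{ij}=\operatorname{sign}v_{ij}(\xi)\cdot\big|\{t:z^\xi(t)=(i,j)\}\big| .$$
For fixed $\xi$ and all but finitely many $t$, the point $z^\xi(t)$ and the sign of the corresponding coordinate of $v$ are locally constant in $\xi$. So $u$ is a continuous odd map to $\mathbb S$, and $z_{u(\xi)}=z^\xi$.

The function $c$ is nondecreasing in $i$ and $j$. Thus (7) gives $\mathcal L\circ u\le(1+o(1))L$. Together with Lemma 5.2, this proves Proposition 7.1. ∎

## 8. Proofs of the theorems

For a surface of revolution, identify $\mathbb L$ with $\mathbb Z\times\mathbb N$ by $m=(-1)^e(b+e)$ and $n=a$. Then $c=|m|+n\nu$, and
$$\mathcal L(v)=\sum_{m,n}|m||v_{mn}|+2\pi\sum_{n\ge1}J(t_n),\qquad t_n=\sum_{m,\ n'<n}|v_{mn'}| .\tag{14}$$

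### Proof of Theorem 1

For the surfaces of §5, combine (4) with Propositions 6.1 and 7.1.

Now let $\rho$ be any unimodal profile. Choose profiles $\rho_l$ on $[0,S]$ as in §5, with $\rho_l\le(1+1/l)\rho$. For a sphere, require $\rho_l/\rho\to1$ uniformly. For a disc, require this on every $[0,S']$ with $S'<S$. Such profiles are obtained by smoothing, closing up the disc near $s=S$, and approximating by sine polynomials.

*The widths converge.* For a sphere this follows from bi-Lipschitz comparison. For a disc, identify its interior with the sphere minus a pole. A mass-continuous sweepout of the disc is then a mass-continuous sweepout for $\rho_l$, with perimeters increased by a factor at most $1+1/l$. Conversely, restrict sweepouts for $\rho_l$ to $\{s\le S'\}$, and let $l\to\infty$ and then $S'\to S$.

*The model values converge.* We have $J_l\to J$ uniformly. So $\mathcal L_l\to\mathcal L$ uniformly on the vectors supported in $\{n<N\}$, for each fixed $N$. This gives $\limsup w_p(\mathcal L_l)\le w_p(\mathcal L)$.

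Conversely, $\mathcal L_l(v)\le L$ implies $2\pi NJ_l(t_N)\le L$. Since $J>0$ on $[0,T)$, it follows that $t_N$ is uniformly close to $T$ when $N$ and $l$ are large. Delete the coordinates with $n\ge N$ and multiply by $T/t_N$. This operation is continuous and odd. Because $J_l$ is decreasing, (14) shows that it increases $\mathcal L_l$ by a factor at most $T/t_N$. Hence $w_p(\mathcal L)\le\liminf w_p(\mathcal L_l)$. ∎

### Proof of Theorem 2

**(a)** Let $A$ denote the right-hand side. The sphere of vectors supported in a set $P$ with $|P|=p+1$ is a parameter space. This gives $w_p(\mathcal L)\le A$.

Since $\nu$ is nondecreasing, $J$ is concave. By (14), $\mathcal L$ is concave on each simplex of $\mathbb S$. Moreover, for a finite set $P$, a maximizer of $|m|+n\nu(t)$ over $P$ can be chosen nondecreasing in $t$. So the maximum of $\mathcal L$ on a simplex with support $P$ is $\int\max_P(|m|+n\nu)\,dt$. This is at least $A$ if the simplex has dimension at least $p$.

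Suppose an odd map $u$ from a parameter space has $\sup\mathcal L\circ u=L<A$. Each simplex of dimension at least $p$ has an interior point where $\mathcal L>L$. By concavity, radial projection from that point to the boundary of the simplex preserves $\{\mathcal L\le L\}$.

Apply these projections equivariantly, in order of decreasing dimension. We obtain an odd map into the $(p-1)$-skeleton of $\mathbb S$, which is impossible.

**(b)** Let $|P|=p$. Every odd map from a parameter space to $\mathbb S$ has a value that vanishes on $P$. At that value, $\mathcal L\ge\int\min_{(m,n)\notin P}(|m|+n\nu)\,dt$. This proves the lower bound.

For the upper bound, let $\mathbb B=\{|m|\le p,\ n\le p\}$. When $|P|\le p$, the minimum over the complement of $P$ is attained in $\mathbb B$. Choose a generic $(p+1)$-dimensional subspace $H\subset\mathbb R^{\mathbb B}$. Every nonzero $h\in H$ then has at most $p$ zero coordinates.

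Since $\nu$ is nonincreasing, a minimizer of $|m|+n\nu(t)$ over $\operatorname{supp}h$ can be chosen nondecreasing in $t$. This gives a vector $v^h\in\mathbb S$, supported in $\operatorname{supp}h$ and with the signs of $h$, for which $\mathcal L(v^h)$ is at most the right-hand side of (b).

Patch these vectors over the unit sphere of $H$, using neighbourhoods on which nonzero coordinates keep their signs. The vectors combined at any point lie in one simplex of $\mathbb S$. By (14), $\mathcal L$ is convex on that simplex. This proves the upper bound.

**Spheroids.** Normalize the semi-axes to $1,1,h$. In terms of the latitude $\phi$, we have $\rho=\cos\phi$ and $ds=\sqrt{1+(h^2-1)\rho^2}\,d\phi$. Put $u=J(t)$. Then
$$\frac{2\pi}{\nu}=\oint\frac{u\,ds}{\rho\sqrt{\rho^2-u^2}}=\int_0^{2\pi}\Big(1+\frac{h^2-1}{\cos^2\psi+u^{-2}\sin^2\psi}\Big)^{1/2}d\psi ,$$
by the substitution $\rho^{-2}=\cos^2\psi+u^{-2}\sin^2\psi$. Since $u$ decreases with $t$, the function $\nu$ runs monotonically from $1/h$ to $1$. It increases if $h>1$ and decreases if $h<1$.

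**(c)** For $\rho(s)=s$ on $[0,1]$, put $J=\cos\alpha$. Then $t=2(\sin\alpha-\alpha\cos\alpha)$, so $dt=2\alpha\sin\alpha\,d\alpha$ and $\nu=\pi/\alpha$. Now apply (b). ∎

As a check, the round sphere has $(T,\nu)=(2\pi,1)$ and the hemisphere has $(T,\nu)=(\pi,2)$. In these cases Theorem 2 recovers the spectra found in [CM] and [M3].

### Proof of Theorem 3

By continuity of the widths, we may assume that the semi-axes are distinct. Give $(2a+e,2b+e)\in\mathbb L$ the *degree* $d'=a+b+e$ and the *rank* $d'^2+2b+e$. Rank is a bijection from $\mathbb L$ to $\mathbb N$. We have
$$c=d'-(1-\nu)a\quad(t\le T_1),\qquad c=d'+(\nu-1)b\quad(t>T_1).$$

Within one degree, $a$ is nonincreasing and $b$ is nondecreasing in the rank. So, by Lemma 5.1, $c$ is nondecreasing in the rank within each degree. In degree $d'$, its values lie between $d'$ and $\nu d'$.

The pinching condition and Lemma 5.1 give $d/(d+1)\le\nu\le(d+1)/d$. Hence, at each $t$, every value in degree $d$ is at least every value in lower degree and at most every value in higher degree.

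Let $z$ have degree $d$ and rank $p$. We have shown that, for every $t$, points of lower rank cost at most $c(z;t)$, and points of higher rank cost at least $c(z;t)$.

The sphere supported on the ranks $0,\dots,p$ gives $w_p(\mathcal L)\le\int c(z;t)\,dt$. Every odd map from a parameter space has a value that vanishes on the ranks $0,\dots,p-1$, which gives the opposite inequality.

By (3) and the definition of $\nu$,
$$\int_0^{T_1}\nu\,dt=\ell_1-(T-T_1),\qquad\int_{T_1}^T\nu\,dt=\ell_3-T_1,\qquad T=\ell_2 .$$
Therefore $\omega_p=\int_0^T c(z;t)\,dt=a\ell_1+e\ell_2+b\ell_3$.

For sharpness, take semi-axes $1,1,h$ with $h<d/(d+1)$, and let $p=d^2+2d$. Here $\nu>1$ on $[0,T)$, $\nu(0)=1/h$, and $\int_0^T\nu\,dt=\ell_3$. The complement of any $p$-element set $P\subset\mathbb Z\times\mathbb N$ satisfies one of two alternatives:

- it contains a point other than $(0,d)$ with $|m|+n\le d$;
- it contains both $(0,d)$ and $(d+1,0)$.

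In either case the integrand in Theorem 2(b) is at most $d\nu$, and it is strictly smaller near $t=0$. Thus $\omega_{d^2+2d}<d\ell_3$. By continuity, this inequality also holds for nearby triaxial ellipsoids. ∎
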